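# Inversions of 132-avoiding permutations and unimodality in Young's lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a partition $\lambda$, let $a_m$ be the number of partitions of $m$ contained in $\lambda$. We prove that $(a_m)$ is unimodal whenever the semi-perimeter $n$ of $\lambda$ is large and $\lambda$ has at least $n^{2-\varepsilon}$ cells, where $\varepsilon>0$ is an absolute constant. This proves Stanton's conjecture on the Carlitz–Riordan $q$-Catalan numbers in all but finitely many cases: for large $N$, the distribution of inversions over the 132-avoiding permutations of $\{1,\dots,N\}$ is unimodal. It also shows that almost all partitions, and almost all self-conjugate partitions, are unimodal.

## 1. Introduction

Krattenthaler [10] constructed a bijection between 132-avoiding permutations and Dyck paths which turns the number of occurrences of the pattern $12\dots k$ into a weight of the path. For $k=2$ the weight is the area under the path, and one obtains
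$$
\sum_{\pi}q^{N(12;\pi)}z^{|\pi|}=\cfrac1{1-\cfrac z{1-\cfrac{zq}{1-\cfrac{zq^2}{1-\cdots}}}},\tag{1.1}
$$
where $\pi$ ranges over the 132-avoiding permutations and $N(12;\pi)$ is the number of non-inversions. The coefficient of $z^N$ is the Carlitz–Riordan $q$-Catalan number. In 1990 Stanton [15] conjectured that this polynomial is unimodal.

The conjecture is part of a more general problem. Call a partition $\lambda$ *unimodal* if the numbers $a_m$ of partitions of $m$ contained in $\lambda$ form a unimodal sequence. The $q$-Catalan numbers correspond to staircases. Sylvester [16] proved that rectangles are unimodal. Stanton found infinitely many partitions that are not, among them $(8,8,4,4)$, and conjectured that all self-conjugate partitions are unimodal.

Zbarsky [18] proved unimodality for shapes that are sufficiently close to a rectangle in terms of their number of rows. For arbitrary $\lambda$, Björner and Ekedahl [2] showed that $a_m$ increases up to $m=|\lambda|/2$. For staircases the limit law is known (Takács [17]), but it does not decide which of two adjacent coefficients is larger. As far as I know, unimodality has not been established for infinitely many staircases.

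We prove the following (Theorem 11).

> *Let $\varepsilon=10^{-6}$. If $n$ is sufficiently large, then every partition with semi-perimeter $n$ and at least $n^{2-\varepsilon}$ cells is unimodal.*

The consequences for 132-avoiding permutations and for almost all partitions are Corollaries 12 and 13. The threshold for $n$ is very large, and I have not computed it. Thus finitely many staircases remain undecided, as do the thin self-conjugate shapes.

The proof uses no formula for the $a_m$. In Section 2 we assume that there is a local minimum at $m$, and we weight the lattice paths inside $\lambda$ so as to favour sizes near $m$. In Section 3 we show that the size of the resulting random path has a smooth distribution. In Section 4 we construct a midpoint of two random paths, and deduce that the weighting must be almost uniform. In Section 5 we study the regions enclosed by two independent paths. In Section 6 this yields a strict concavity estimate at $m$, which contradicts the assumption.

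Several ideas come from earlier work. Lemma 1 adapts Proctor's linear algebra method [14]. Exponential weighting and Fourier analysis were applied to related polynomials, which have product formulas, in [12, 13]. The midpoint construction is a variant of the discrete Prékopa–Leindler inequalities of [7, 8, 9], with an entropy argument modelled on Lehec's [11]. The scale $n^{2/3}$ in Section 3 is the one found by Ferrari and Spohn [5] for a path near a curved barrier. The results that we quote are collected in an appendix.

We close the introduction with notation. The size of $\lambda$ is $|\lambda|$, its conjugate is $\lambda'$, and its *semi-perimeter* is $n=\lambda_1+\lambda_1'$. We always assume that $n$ is large, and we put $\Lambda=n^\varepsilon$. The letters $c,C$ denote positive absolute constants which may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$. A quantity is *negligible* if it is uniformly $O(n^{-A})$ for every $A$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Polynomially many such events hold simultaneously w.o.p.

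## 2. Partitions inside a given shape and random lattice paths

We encode $\mu\subseteq\lambda$ by the word $x=x_1\dots x_n$ with $\lambda_1'$ ones and $\lambda_1$ zeros in which exactly $\mu_j$ zeros stand to the right of the $j$-th one. Its *heights* are $h_i(x)=x_1+\dots+x_i$. Let $u$ be the word of $\lambda$, and put $d_i(x)=h_i(u)-h_i(x)$. The set $\Omega$ of all these words is characterized by $d_i\ge0$ and $d_n=0$. The size $|x|:=|\mu|$ equals $|\lambda|-\sum_i d_i(x)$. We shall often use the following observation.

**(E)** If $i<j$, $x_i=1$ and $x_j=0$, then exchanging these two letters lowers $h_i,\dots,h_{j-1}$ by one. The new word lies in $\Omega$ and has size $|x|-(j-i)$.

**Lemma 1.** *We have $a_{m-1}\ge a_m$ for $m>|\lambda|-n/4$.*

*Proof.* On the space with orthonormal basis $\Omega$, let $\partial_i$ lower $h_i$ by one if $x_ix_{i+1}=10$, and give $0$ otherwise. Since $\Omega$ is closed under pointwise maxima and minima of heights, $\partial_i^*\partial_j=\partial_j\partial_i^*$ for $i\ne j$. Hence, if $c_i\ge0$ and $\partial=\sum\sqrt{c_i}\,\partial_i$, the operator $\partial^*\partial-\partial\partial^*$ is diagonal. Its entry at $x$ is at least $f(x)=\sum c_i(x_i-x_{i+1})$.

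Write $u=1^{k_1}0^{l_1}1^{k_2}0^{l_2}\cdots$ with positive exponents, and let the factor $1^{k_j}0^{l_j}$ end at position $s_j$, with $s_0=0$. Choose $c_i=(i-s_{j-1})(s_j-i)$ for $s_{j-1}\le i\le s_j$. Then $f(u)=\sum k_jl_j\ge n/2$, and
$$f(u)-f(x)=\sum_i d_i(x)(2c_i-c_{i-1}-c_{i+1})\le2(|\lambda|-|x|).$$
Thus $f(x)>0$ when $|x|=m$, and $\partial$ is injective on the span of these words. $\square$

**From now until the end of the proof of Theorem 11, we assume that $|\lambda|\ge n^2/\Lambda$ and that $\lambda$ is not unimodal.** By Theorem A1 and Lemma 1, there is an $m$ with
$$a_{m-1}\ge a_m\le a_{m+1},\qquad |\lambda|/2\le m\le|\lambda|-n/4.\tag{2.1}$$

The least concave majorant of $j\mapsto\log a_j$ vanishes at $0$ and at $|\lambda|$, and it is at most $n\log2$. Let $-t$ be the slope of a supporting line at $m$. By (2.1),
$$-2\Lambda/n\le t\le3.$$
Let $\mathbb P$ be the distribution on $\Omega$ proportional to $e^{t|x|}$, and put
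$$p(j)=\mathbb P(|x|=j),\qquad p^*=\max_jp(j)\ge n^{-2},\qquad \varphi(\theta)=\mathbb E\,e^{\mathrm i\theta|x|}.$$
By the choice of $t$, there are $m_1\le m\le m_2$ with $p(m_1)=p(m_2)=p^*$. Finally, let $r=\min(n,1/|t|)$ and $R=\Lambda^2r$.

An *excursion* of $x$ is a maximal interval of indices $i$ with $d_i(x)>0$.

**Lemma 2.** *W.o.p. every excursion has length at most $R$.*

*Proof.* If $t\le1/n$, then $R\ge n$. Otherwise, suppose that $[i,j-1]$ is an excursion. Then $x_i=0$ and $x_j=1$, and exchanging these letters gives a word in $\Omega$. So this event has probability at most $e^{-t(j-i)}$, and $tR=\Lambda^2$. $\square$

By Theorem A2, the number $N$ of ones, or of zeros, in any fixed set of positions satisfies w.o.p.
$$|N-\mathbb EN|\le\sqrt{\Lambda\,\mathbb EN}+\Lambda.\tag{2.2}$$
We call $x$ *typical* if (2.2) holds for both letters and for all intervals.

Put $\rho_i=\mathbb P(x_i=1)\in(0,1)$, $\omega_i=\rho_i(1-\rho_i)$ and $g_i=\log(\rho_i/(1-\rho_i))$. For $i<j$, observation (E) gives $\rho_j\ge e^{-|t|(j-i)}\rho_i$ and $1-\rho_i\ge e^{-|t|(j-i)}(1-\rho_j)$. Therefore
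$$g_j\ge g_i-2|t|(j-i).\tag{2.3}$$
The *bend*, *mass* and *scale* of an interval $I=[i,j]$ are, respectively,
$$\kappa(I)=g_j-g_i+3|t|(j-i),\qquad k(I)=\sum_{l\in I}\omega_l,\qquad v(I)=|I|\sqrt{k(I)}.$$
By (2.3), the bend increases with $I$, it is at least $|t|(j-i)$, and $g$ varies by at most $2\kappa(I)$ on $I$.

In particular, suppose that $\kappa(I)\le1$. Then one letter, which we call *rare*, has probability $\asymp k(I)/|I|$ at every position of $I$. The other, *common*, letter has probability at least $c$. We call $I$ *straight* if $\kappa(I)\le1$ and $\kappa(I)\sqrt{k(I)}\le\Lambda$. Subintervals of straight intervals are straight.

## 3. Smoothness of the distribution of the size

We first show that a straight interval $I$ tends to contribute fluctuations of order roughly $v(I)$. Write $A_I=A_I(x)=\sum_{i\in I}h_i(x)$.

**Lemma 3.** *Let $\mathcal I$ be a family of at least $\Lambda$ disjoint straight intervals, each of mass at least $\Lambda^3$. On an enlarged probability space there is a $\sigma$-algebra $\mathcal G$ with the following properties.*

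1. *Given $\mathcal G$, the $A_I$ are independent and $|x|-\sum_IA_I$ is constant.*
2. *W.o.p., for at least $c|\mathcal I|$ of the intervals $I$ there is a real interval $E_I$ of length $C\Lambda v(I)$, determined by $\mathcal G$, such that for all real $a$*
$$\mathbb P\big(A_I\in E_I,\ |A_I-a|\ge c\,v(I)/\Lambda\ \big|\ \mathcal G\big)\ge\tfrac14.$$

*Proof.* For each $I$ put $k=k(I)$ and $\ell_0=\lfloor|I|/3\rfloor$. Choose $\ell=\ell_I$ uniformly in $\{\ell_0+1,\dots,2\ell_0\}$, independently of everything else. Pair each of the first $\ell_0$ positions $i$ of $I$ with $i+\ell$. Let $\mathcal G$ be generated by the $\ell_I$, the unpaired letters, and the sum of the two letters in each pair. It determines all heights outside the intervals, which gives (1).

Let $M$ be the number of pairs in $I$ with sum $1$, and let $Y$ be the number that read $10$. Given $\mathcal G$, we have $A_I=\ell Y+\text{const}$.

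Suppose that $x$ is typical. The first $\ell_0$ positions contain at least $ck$ rare letters. Each of them is paired with a common letter for a proportion at least $c$ of the choices of $\ell$. Since $M\le Ck$ for every choice, we have $M\ge ck$ with probability at least $c$. So w.o.p. $M\ge ck$ for at least $c|\mathcal I|$ intervals. Moreover, $2Y-M$ is the difference between the numbers of ones in two subintervals of equal length. Hence, for typical $x$,
$$|2Y-M|\le C\big(\kappa(I)k+\sqrt{\Lambda k}\big)\le C\Lambda\sqrt k.\tag{3.1}$$
By Markov's inequality, w.o.p. (3.1) has conditional probability at least $1/2$ given $\mathcal G$.

By (E) and double counting,
$$(M-y+1)\,\mathbb P(Y=y-1\mid\mathcal G)\ge e^{-|t|\ell}\,y\,\mathbb P(Y=y\mid\mathcal G),$$
where $|t|\ell\le\kappa(I)\le\Lambda/\sqrt k$. Let $M\ge ck$, and let $y$ be in the range (3.1). If we lower $y$ by one $\lfloor\sqrt k/\Lambda\rfloor$ times, each step multiplies the probability by at least $1-C\Lambda/\sqrt k$. It follows that $\mathbb P(Y=y\mid\mathcal G)\le C\Lambda/\sqrt k$. Thus any $c\sqrt k/\Lambda$ values in the range (3.1) have total probability at most $1/4$, which proves (2). $\square$

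Call an index $i$ *loose* in $x$ if $h_i$ alone can be changed without leaving $\Omega$. Every factor $10$ gives a loose index.

**Lemma 4.**

1. *Let $\mathcal I$ be a family of disjoint straight intervals, each of mass at least $\Lambda^3$, on which $\omega_i\ge\omega$. Put $\sigma^2=\sum v(I)^2$. Then $\varphi(\theta)$ is negligible for $\Lambda^{20}/\sigma\le|\theta|\le\omega/\Lambda^7$.*
2. *If w.o.p. there are at least $N\ge\Lambda$ loose indices, then $\varphi(\theta)$ is negligible for $\sqrt{\Lambda/N}\le|\theta|\le\pi$.*

*Proof.* Re (1): Put $v_0=1/(\Lambda^2|\theta|)\ge\Lambda^5/\omega$. A subinterval of $I$ of length $\ell$ has scale $\asymp(\ell/|I|)^{3/2}v(I)$. If its scale is $\asymp v_0$, then its mass is at least $c(v_0\omega)^{2/3}\ge\Lambda^3$.

If some $v(I)\ge\Lambda^{15}v_0$, take $c\Lambda^{10}$ disjoint subintervals of this $I$ with scales in $[cv_0,v_0]$. Otherwise, shorten each interval of scale greater than $v_0$ until its scale lies in $[cv_0,v_0]$. In both cases the new family satisfies $|\theta|v(I)\le\Lambda^{-2}$ and $\theta^2\sum v(I)^2\ge c\Lambda^6$.

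Pass to a subfamily whose scales agree up to a factor $2$ and which has $\theta^2\sum v(I)^2\ge\Lambda^5$. It has more than $\Lambda$ members. For an interval as in Lemma 3(2), and a conditionally independent copy $A_I'$ of $A_I$,
$$\big|\mathbb E(e^{\mathrm i\theta A_I}\mid\mathcal G)\big|^2=\mathbb E\big(\cos\theta(A_I-A_I')\mid\mathcal G\big)\le1-c\,\theta^2v(I)^2/\Lambda^2.$$
The product of these bounds is negligible.

Re (2): Mark each index independently with probability $1/2$, and select the marked indices that have no marked neighbour. W.o.p. at least $cN$ loose indices are selected. Given the selection and all other heights, the heights at these indices are independent. Each takes two adjacent values with odds $e^t$, where $|t|\le3$. Hence $|\varphi(\theta)|\le e^{-cN\theta^2}$ up to a negligible term. $\square$

We call $s\in[1,n^2]$ a *smoothing length* if $\varphi(\theta)$ is negligible for $1/s\le|\theta|\le\pi$. In that case the finite differences of $p$ satisfy
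$$|\Delta^ip(j)|\le Cp^*s^{-i},\qquad i=1,2,3.\tag{3.2}$$
To see this, fix a smooth compactly supported $\chi$ which equals $1$ on $[-1,1]$. Up to a negligible error, $p$ equals its convolution with the kernel whose Fourier transform is $\chi(s\theta)$. The $i$-th difference of this kernel has $\ell^1$-norm $O(s^{-i})$.

**Lemma 5.** *The number $n^{1/200}r$ is a smoothing length. If $r\ge n^{1/20}$, then so is the larger number $r^{7/6}\Lambda^{-22}$.*

*Proof.* First let $r\ge n^{1/20}$. Since $p(m_2)\ge n^{-2}$, some typical word has size at least $n^2/(2\Lambda)$. Its Durfee square has side at least $n/(2\Lambda)$. Hence this word has a prefix with at least $n/(2\Lambda)$ ones, followed by at least $n/(2\Lambda)$ zeros. By (2.2), the corresponding expectations are at least $n/(3\Lambda)$. Consequently, with $g_0=\log(6\Lambda)$, there are positions $i_1,i_2$ such that
$$i_2-i_1\ge n/(7\Lambda),\qquad g_{i_1}\ge-g_0,\qquad g_{i_2}\le g_0.$$

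Let $i_3$ be the last position in $[i_1,i_2]$ with $g_{i_3}>g_0+2$, or let $i_3=i_1$ if there is none. By (2.3), $i_2-i_3\ge r/(7\Lambda)$. Let $J$ consist of the $\lfloor r/(7\Lambda)\rfloor$ positions following $i_3$. Again by (2.3), $|g_i|\le g_0+2$ on $J$. So $\omega_i\ge c/\Lambda$ on $J$, and $\kappa(J)\le C\log n$.

Cut $J$ into pieces of length $\lfloor|J|^{2/3}\rfloor$. At least half of them have bend at most $C|J|^{-1/3}\log n$, and these are straight. Their masses exceed $\Lambda^3$, and
$$\sum v(I)^2\ge c|J|^{7/3}/\Lambda\ge r^{7/3}\Lambda^{-4}.$$
Lemma 4(1) now covers $\Lambda^{22}r^{-7/6}\le|\theta|\le\Lambda^{-9}$. In a typical word, any $\Lambda^3$ consecutive positions of $J$ contain both letters, so there are at least $cr/\Lambda^4$ loose indices. Lemma 4(2) covers the remaining $\theta$.

Now let $r<n^{1/20}$, so that $R\le n^{1/16}$. By Lemma 2, some word of size $m_1\le|\lambda|-n/4$ has all its excursions of length at most $R$. This word has at least $n/(4R^2)$ excursions, and each contains an index $i$ with $u_iu_{i+1}=10$. So $u$ has at least $n/(4R^2)$ such indices.

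In an arbitrary word $x$, such an index is either loose or lies in an excursion. Every excursion contains a loose index, given by a factor $01$. Hence w.o.p. there are at least $n/(4R^3)\ge n^{3/4}$ loose indices. By Lemma 4(2), $n^{1/3}$ is a smoothing length. $\square$

## 4. The midpoint of two random paths

A *corridor* is a nonempty set consisting of all 0-1 words of a given length and final height whose heights lie between prescribed integer bounds. The set $\Omega$ is an example.

Given two distributions on a corridor, we generate words $x$ and $y$ with these distributions letter by letter. Let $\alpha_i$ be the conditional probability of $x_i=1$ given $x_1\dots x_{i-1}$, and define $\beta_i$ similarly for $y$. At step $i$ we draw a new uniform number in $[0,1]$. We put $x_i=1$ if it is less than $\alpha_i$, and $y_i=1$ if it is less than $\beta_i$.

At the same time we build two further words $z,z'$. Call step $i$ *free* if $h_{i-1}(z)=h_{i-1}(z')$. If $x_i=y_i$, both $z$ and $z'$ receive this letter. If $x_i\ne y_i$, one receives $1$ and the other $0$. When the step is not free, the $1$ goes to the lower word. When it is free, we use one of two rules.

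(a) The $1$ goes to the word whose heights so far have the smaller sum, and to $z$ in case of a tie.

(b) The recipient of the $1$ is chosen by a fair coin.

We always have $h_i(z)+h_i(z')=h_i(x)+h_i(y)$ and $|h_i(z)-h_i(z')|\le1$. Hence $z$ and $z'$ lie in the corridor. The disagreements between $x$ and $y$ are alternately free and not free, and their number is even.

**Lemma 6.** *The entropies satisfy $H(z)+H(z')\ge H(x)+H(y)+G$, where $G=0$ under rule* (a), *and $G=\mathbb E\sum_{i\text{ free}}(\alpha_i-\beta_i)^2$ under rule* (b).

*Proof.* Condition on the whole construction before step $i$. At a free step under rule (b), both $z_i$ and $z_i'$ equal $1$ with probability $(\alpha_i+\beta_i)/2$. In all other cases the two probabilities are $\alpha_i$ and $\beta_i$, in some order. The binary entropy function has second derivative at most $-4$, so the first case gains at least $(\alpha_i-\beta_i)^2$. Now use the chain rule and the fact that conditioning does not increase entropy. $\square$

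**Lemma 7.** *We have $p(m)=(1-o(1))p^*$, and $|t|\le C/s$ for every smoothing length $s$. In particular, $|t|\le1/n$ and $r=n$.*

*Proof.* Put $L_0=n^{1/400}r$, and for real $w$ let
$$F(w)=\log\sum_jp(j)e^{-(j-w)^2/(2L_0^2)}.$$
By Lemma 5 and (3.2), for integers $w$,
$$e^{F(w)}=\big(p(w)+o(p^*)\big)\sum_je^{-j^2/(2L_0^2)}.\tag{4.1}$$

Suppose that $e^{F(w)},e^{F(w')}\ge n^{-3}$. Let $x$ have distribution proportional to $\mathbb P(x)e^{-(|x|-w)^2/(2L_0^2)}$, and define $y$ in the same way from $w'$. Both distributions are at most $n^3\mathbb P$, so Lemma 2 applies to them.

Construct $z,z'$ by rule (a). On an interval where $h_i(z)\ne h_i(z')$, the difference $h_i(x)-h_i(y)$ is a nonzero constant. Such an interval lies in an excursion of $x$ or of $y$. Rule (a) therefore ensures that w.o.p. $\big||z|-|z'|\big|\le R$. With $\bar w=(w+w')/2$, we also have
$$(|z|-\bar w)^2+(|z'|-\bar w)^2\le(|x|-w)^2+(|y|-w')^2+\tfrac12(|z|-|z'|)^2.$$
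Since $|z|+|z'|=|x|+|y|$, Lemma 6 and Fact A3 give
$$2F(\bar w)\ge F(w)+F(w')-\eta,\qquad\eta=R^2/L_0^2=o(1).$$

Let $F_0=\min(F(m_1),F(m_2))$, and note that $e^{F_0-\eta}\ge n^{-3}$. The closed set $\{w:F(w)\ge F_0-\eta\}$ contains $m_1$ and $m_2$, and it is stable under both maps $w\mapsto(w+m_i)/2$. It therefore contains $[m_1,m_2]$. By (4.1), the first assertion follows.

By (2.1), $p(m\pm1)\ge e^{\pm t}p(m)$. Hence $|t|\,p(m)\le\max|\Delta p|$, and (3.2) gives $|t|\le C/s$. Taking $s=n^{1/200}r$ shows that $|t|r<1$, so that $r=n$. $\square$

Rule (b) gives a strict form of concavity.

**Lemma 8.** *On a corridor, let $T(x)=\sum\gamma_ix_i+\mathrm{const}$, where $\sum\gamma_i^2\le\Gamma^2$ and $\sum|\gamma_i-\gamma_{i+1}|\le M$. Let $-\Theta\le\psi''\le-\Gamma^{-2}$, and put $F(w)=\log\sum_xe^{\psi(T(x)-w)}$. Then, for $w\ge M$,*
$$F(w)+F(-w)\le2F(0)-\frac{w^2}{8\Gamma^2}+\frac{\Theta M^2}4.$$

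*Proof.* Let $x$ and $y$ have distributions proportional to $e^{\psi(T-w)}$ and $e^{\psi(T+w)}$, respectively, and use rule (b). Pairing each free disagreement with the next disagreement, we find
$$|T(z)-T(z')|\le M,\qquad|T(x)-T(y)|\le M+2\sum_{i\text{ free},\ x_i\ne y_i}|\gamma_i|.$$
The last sum has expectation $\mathbb E\sum_{i\text{ free}}|\gamma_i||\alpha_i-\beta_i|\le\Gamma\sqrt G$. Put $V=\mathbb E(T(x)-T(y)-2w)^2$. Then $2w\le\sqrt V+M+2\Gamma\sqrt G$, and so $w^2\le2(V+4\Gamma^2G)$.

Since $T(z)+T(z')=T(x)+T(y)$, the bounds on $\psi''$ give
$$\mathbb E\big[\psi(T(z))+\psi(T(z'))\big]\ge\mathbb E\big[\psi(T(x)-w)+\psi(T(y)+w)\big]+\frac V{4\Gamma^2}-\frac{\Theta M^2}4.$$
Add the inequality of Lemma 6 and apply Fact A3. $\square$

If we applied Lemma 8 to $\Omega$ itself, then $\Gamma$ would be of order $n^{3/2}$, which may be much larger than the smoothing length. We shall instead apply it to selected parts of the difference of two paths.

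## 5. The regions enclosed by two independent paths

We now know that $|t|\le1/n$. Completing the first row of $\mu$ to length $\lambda_1$ is an at most $n$-to-one map, so $\rho_1\ge1/(en)$. Similarly $1-\rho_n\ge1/(en)$. By (2.3), it follows that $\omega_i\ge c/n$ for all $i$, and that $\kappa([1,n])\le3\log n$.

Working from left to right, partition $[1,n]$ into straight intervals $I_1,I_2,\dots$, each as long as possible. We call them *blocks*. If $I$ is not the last block, then the interval $I^+$ obtained by adding the next position is not straight. Hence either $|I|\ge n^{2/3}$ or $\kappa(I^+)\ge\Lambda n^{-1/3}$. So there are at most $2n^{1/3}$ blocks. Put
$$v_j=\max(v(I_j),n),\qquad\sigma^2=\Lambda^4n^{7/3}+\sum_jv_j^2,\qquad s=\sigma\Lambda^{-25}.$$
Note that $n^{7/6}\le\sigma\le n^2$.

We claim that $s$ is a smoothing length. If $\sigma^2\le4\Lambda^4n^{7/3}$, this follows from Lemma 5. Otherwise, the blocks of mass at least $\Lambda^3$ satisfy $\sum v(I)^2\ge\sigma^2/2$. Then Lemma 4(1) covers $1/s\le|\theta|\le c/(n\Lambda^7)$, and Lemma 5 covers the rest.

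By Lemma 7, $|t|\sigma\le C\Lambda^{25}$. Hence at most $\Lambda^{51}$ blocks have $|t|v_j>1$. We call these blocks *exceptional*, and we put $K=\Lambda^{53}$.

Let $x,x'$ be independent with distribution $\mathbb P$. Put $S_i=x_i+x_i'$ and $\delta_i=h_i(x)-h_i(x')$, so that $|x|-|x'|=\sum\delta_i$. Call $i$ a *split position* if $S_i=1$. The word $S$ determines $|x|+|x'|$ and the numbers $D_i=d_i(x)+d_i(x')$. Given $S$, the sequence $\delta$ is therefore uniformly distributed among the walks from $0$ to $0$ which have steps $\pm1$ at the split positions, have steps $0$ elsewhere, and satisfy $|\delta_i|\le D_i$.

A *bubble* $B=[i,j-1]$ is a maximal interval on which $\delta\ne0$. Its steps are those at the positions $i,\dots,j$, and its *area* is $a(B)=\sum_{l\in B}|\delta_l|$. Given $S$ and $|\delta|$, the signs of the bubbles are independent and uniform.

**Lemma 9.** *W.o.p. no bubble meets more than $K$ blocks.*

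*Proof.* Call $[i,j]$ a *gate* if $(i,j]$ contains at least $8\max(D_i,D_j)^2$ split positions. Gates are determined by $S$.

Condition on $S$ and on $|\delta|$ outside $(i,j)$, and suppose that $a=|\delta_i|$ and $b=|\delta_j|$ are positive. Let $k$ be the number of split positions in $(i,j]$, and let $N_\pm$ be the number of unrestricted walks with $k$ steps $\pm1$ from $a$ to $\pm b$. The absolute values of these walks form a distributive lattice, with weight $2^{\#\text{zeros}}$. The condition $|\delta|\le D$ is decreasing, and the absence of a zero is increasing. By Fact A4 and the reflection principle, the probability that a gate contains no zero is at most
$$\frac{N_+-N_-}{N_++N_-}\le\frac{4ab}k\le\frac12.$$
Here the first inequality follows by writing $N_-/N_+$ as a product of $a$ factors, each at least $1-4b/k$. Thus w.o.p. no bubble contains $\Lambda$ disjoint gates.

Divide the blocks into groups of $\lceil10\log_2n\rceil$ consecutive blocks. Call a group *regular* if it has no exceptional block and its union has bend at most $1$. At most $\Lambda^{51}+3\log n$ groups are not regular. So a bubble meeting more than $K$ blocks contains at least $\Lambda$ regular groups. It remains to show that w.o.p. the union $U$ of a regular group contains a gate.

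On $U$ we have $\omega_i\asymp\omega$ for some $\omega$. By the pigeonhole principle, $U$ contains seven blocks $J_1<\dots<J_7$ with lengths in some range $[\ell,2\ell)$. Put $k=\ell\omega$. Since $J_2^+$ is not straight but has bend at most $1$,
$$k\ge c\Lambda^2,\qquad\kappa(J_2^+)\ge c\Lambda/\sqrt k.$$
Each block $I\subseteq U$ satisfies $|I|\sqrt k\le C\max(v(I),v(J_1))$, whence $|t||U|\sqrt k\le C\log n$. It follows that $g_j-g_i\ge c\Lambda/\sqrt k$ for all $i\in J_1$ and $j\in J_3$.

Pair the first $\ell$ positions of $J_1$ with the first $\ell$ positions of $J_3$. Let $Y$ and $Y'$ count the pairs reading $10$ and $01$, respectively. In a typical word, $Y'-Y\ge c\Lambda\sqrt k$ and $Y'\le Ck$.

Put $d=\lceil\sqrt{k/\Lambda}\rceil$. Suppose that $d_i(x)\ge d$ from the beginning of $J_1$ to the end of $J_3$. Then any $d$ of the pairs $01$ can be reversed without leaving $\Omega$. By double counting, the probability that this occurs together with given typical values $(Y,Y')=(y,y')$ is at most
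$$e^{|t||U|d}\binom{y+d}d\Big/\binom{y'}d\le C\Big(\frac{y+d}{y'}\Big)^d\le Ce^{-c\sqrt\Lambda}.$$
So w.o.p. each of $x,x'$ has $d_i<d$ somewhere from $J_1$ to $J_3$. The same holds from $J_5$ to $J_7$.

Finally, a typical $x'$ has at least $c\ell$ common letters in $J_4$. By (2.2), w.o.p. $x$ has at least $ck$ rare letters at these positions. Hence $J_4$ contains at least $ck$ split positions.

We need the gate only when $U$ lies in a bubble. In that case one word is below the other throughout $U$. At the two indices $i<j$ just found for the lower word, we have $D_i,D_j<2d$. Since $d^2\le Ck/\Lambda$, the interval $[i,j]$ is a gate. $\square$

For an interval $J$, and for the index $j$ of a block, define
$$\Sigma(J)^2=\min_{y\in\mathbb R}\sum_{i\in J\text{ split}}(i-y)^2,\qquad\tilde v_j=\max_lv_l\,2^{-|j-l|/K}.$$
Summing a geometric series gives $\sum\tilde v_j^2\le CK\sigma^2$.

**Lemma 10.** *W.o.p. the following hold.*

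1. *If $J$ is a union of $N$ consecutive blocks, then $\Sigma(J)\le\Lambda N^2\max_{I_j\subseteq J}v_j$.*
2. *For every $j$, the bubbles meeting $I_j$ satisfy $\sum a(B)^2\le K^6\tilde v_j^2$.*

*Proof.* Re (1): By (2.3), $\omega_j\ge c\min(\omega_i,\omega_l)$ whenever $i\le j\le l$. Let $y\in J$ maximize $\omega_y$. For a block $I\subseteq J$, let $I_j$ be the longest among the blocks from $I$ to the block of $y$, inclusive. Then $k(I)\le Ck(I_j)$, and every position of $I$ is within $N|I_j|$ of $y$. If $x,x'$ are typical, then $I$ has at most $C(k(I)+\Lambda)$ split positions. They contribute at most $C\Lambda N^2v_j^2$ to the sum defining $\Sigma(J)^2$. Now sum over $I$.

Re (2): Condition on $S$ and on $B=[i,l-1]$ being a bubble. By Fact A4, its area is stochastically at most that of a positive excursion with the same step positions and no upper bound. If $\xi_\nu$ are the steps of the latter, then its area is $|\sum(\nu-y)\xi_\nu|$ for every $y$. Independent uniform signs form a positive excursion with probability at least $cn^{-3/2}$. Hence Hoeffding's inequality shows that w.o.p. $a(B)\le\Lambda\Sigma([i,l])$ for all bubbles.

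The intervals $[i,l]$ of different bubbles are disjoint, and $\Sigma^2$ is superadditive. By Lemma 9, the sum in (2) is therefore at most $\Lambda^2\Sigma(J)^2$, where $J$ is the union of the blocks within distance $K$ of $I_j$. By (1), $\Lambda\Sigma(J)\le2\Lambda^2(2K+1)^2\tilde v_j\le K^3\tilde v_j$. $\square$

## 6. The unimodality theorem

**Theorem 11.** *There is an $n_0$ such that every partition $\lambda$ with $n=\lambda_1+\lambda_1'\ge n_0$ and $|\lambda|\ge n^{2-10^{-6}}$ is unimodal.*

*Proof.* We derive a contradiction from (2.1). Put
$$L=\sigma n^{-1/20},\qquad w=\lfloor\sigma n^{-1/100}\rfloor,\qquad Q(j)=p(m+j)p(m-j).$$
Let $\tilde Q$ be the convolution of $Q$ with the centred normal density of variance $L^2$. We estimate $\tilde Q(w)/\tilde Q(0)$ in two ways.

*Step 1: the lower bound.* By (3.2), $|\Delta^iQ|\le C(p^*)^2s^{-i}$ for $i\le3$. The function $Q$ is even, and $Q(1)\ge Q(0)$ by (2.1). Quadratic interpolation at $-1,0,1$ therefore gives $Q(w)\ge Q(0)-C(p^*)^2(w/s)^3$. At integers we have $|\tilde Q-Q|\le C(p^*)^2L/s$, and $Q(0)\sim(p^*)^2$ by Lemma 7. Since $s=\sigma\Lambda^{-25}$, we obtain
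$$\tilde Q(w)\ge(1-n^{-0.029})\,\tilde Q(0),\qquad\tilde Q(0)\ge\tfrac12n^{-4}.\tag{6.1}$$

*Step 2: large and small blocks.* Call $I_j$ *dominant* if $\tilde v_j=v_j$. Any block $I_l$ that attains the maximum in the definition of some $\tilde v_j$ is dominant.

Let $b$ be the largest number of the form $2^iL/K^4$, with $i\ge0$ an integer, such that either $i=0$ or at least $K^8$ dominant blocks have $b/2<v_j\le b$. In both cases
$$n^{1.1}\le b\le2\sigma/K^4.$$
Call $I_j$ *small* if $\tilde v_j\le b$, and *large* otherwise. There are at most $2K^8\log_2n$ dominant blocks with $v_j>b$. Each large block is within $2K\log_2n$ blocks of one of them. Hence there are at most $K^{10}$ large blocks.

A *window* is a maximal run of large blocks, together with the next block if there is one. A bubble is *exposed* if it meets a small block. Put
$$\tau^2=L^2+\tfrac14\sum_{B\text{ exposed}}a(B)^2,\qquad\Gamma=K^{21}\sigma.$$
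We claim that w.o.p.
$$\max_{B\text{ exposed}}a(B)\le K^3b,\qquad\Lambda K^3b\le\tau\le K^4\sigma,\qquad\sum_{W\text{ window}}\Sigma(W)^2\le\Gamma^2.\tag{6.2}$$

All of this follows from Lemma 10, except for the lower bound on $\tau$. That bound is clear if $b=L/K^4$. Otherwise, apply Lemma 3 to the dominant blocks with $b/2<v_j\le b$. These blocks are small, and their masses exceed $\Lambda^3$. Conditioning also on $x'$, we see that w.o.p. at least $cK^8$ of them satisfy
$$\Big|\sum_{i\in I}\delta_i\Big|=|A_I(x)-A_I(x')|\ge cb/\Lambda.$$
On the other hand, Hoeffding's inequality for the signs of the bubbles gives, w.o.p.,
$$\Big(\sum_{i\in I}\delta_i\Big)^2\le\Lambda\sum_B\Big(\sum_{i\in B\cap I}|\delta_i|\Big)^2.$$
Summing over these blocks, we get $\tau^2\ge cK^8b^2/\Lambda^3$. This proves (6.2).

*Step 3: classes of pairs.* Put two pairs $(x,x')$ in the same *class* if they have the same $S$, the same exposed bubbles, and the same $|\delta|$ on these bubbles. Whether (6.2) holds depends only on the class.

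Let $\delta'$ be obtained from $\delta$ by replacing it by $0$ on the exposed bubbles. Within a class, the signs of the exposed bubbles are independent, uniform, and independent of $\delta'$. The walk $\delta'$ has steps $\pm1$ at the split positions which are not steps of exposed bubbles. It is uniformly distributed subject to two conditions: $|\delta_i'|\le D_i$ everywhere, and $\delta_i'=0$ on the small blocks and on or next to the exposed bubbles. Thus the subword of $x$ at these remaining split positions is uniform on a corridor, and this corridor is invariant under exchanging the two letters. We have
$$\frac{|x|-|x'|}2=T+\sum_{B\text{ exposed}}\pm\frac{a(B)}2,\qquad T=\frac12\sum_i\delta_i'.$$

All nonzero steps of $\delta'$ lie in windows, and $\delta'$ vanishes just before and at the end of each window. Consequently $T=\sum\gamma_i(x_i-\frac12)$, the sum being over the remaining split positions. Here $\gamma_i=y_W-i$ for $i\in W$, where $y_W$ attains the minimum in $\Sigma(W)$. Under (6.2) we have $\sum\gamma_i^2\le\Gamma^2$. The total variation of the sequence $(\gamma_i)$ is at most $3n$.

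*Step 4: the upper bound.* The Fourier transform of $Q$ is
$$\hat Q(\theta)=\mathbb E\big[\mathbf 1_{|x|+|x'|=2m}\,e^{\mathrm i\theta(|x|-|x'|)/2}\big].$$
Since $s$ is a smoothing length and $Q$ is a product of two copies of $p$, this is negligible for $2/s\le|\theta|\le\pi$. Put $\theta_0=1/(K^3b)$, so that $2/s\le\theta_0\le1$. Up to a negligible error,
$$\tilde Q(y)=\frac1{2\pi}\int_{-\theta_0}^{\theta_0}\hat Q(\theta)e^{-L^2\theta^2/2-\mathrm iy\theta}\,d\theta.$$

Split $\hat Q$ according to the classes with $|x|+|x'|=2m$. The classes violating (6.2) contribute a negligible amount. To each other class $\mathcal C$ we apply Fact A5 with the numbers $a(B)/2$. This gives
$$\tilde Q(y)=\sum_{\mathcal C}\mathbb P(\mathcal C)f_{\mathcal C}(y)+O(n^{-20}),\qquad f_{\mathcal C}(y)=\mathbb E\big(e^{\psi_{\mathcal C}(T-y)}\mid\mathcal C\big),$$
where $\psi_{\mathcal C}$ is even and $-2L^{-2}\le\psi_{\mathcal C}''\le-\Gamma^{-2}$.

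By the symmetry of the corridor, $f_{\mathcal C}$ is even. Lemma 8, with $M=3n\le w$, yields
$$\log\frac{f_{\mathcal C}(w)}{f_{\mathcal C}(0)}\le-\frac{w^2}{16\Gamma^2}+\frac{9n^2}{4L^2}\le-c\,n^{-1/50}K^{-42}+Cn^{-7/30}.$$
Since $K^{42}=n^{0.002226}$, it follows that
$$\tilde Q(w)\le(1-n^{-0.023})\,\tilde Q(0)+O(n^{-20}).$$
This contradicts (6.1). $\square$

**Corollary 12.** *For all sufficiently large $N$, the coefficient of $z^N$ in (1.1) is a unimodal polynomial in $q$. Equivalently, the number of 132-avoiding permutations of $\{1,\dots,N\}$ with $m$ inversions is unimodal in $m$.*

*Proof.* Under the bijection of [10], $N(12;\pi)$ is the number of full cells between the Dyck path and the axis. The cells between this path and the highest Dyck path form a partition inside $(N-1,N-2,\dots,1)$. Its size is $\binom N2-N(12;\pi)$, the number of inversions of $\pi$, and every partition inside the staircase arises exactly once. The staircase has semi-perimeter $2N-2$ and $\binom N2$ cells, so Theorem 11 applies. $\square$

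**Corollary 13.** *The proportion of partitions of $N$ which are not unimodal is $O(\exp(-N^c))$. The same holds for the self-conjugate partitions of $N$.*

*Proof.* If $\lambda_1,\lambda_1'\le N^{1/2+\varepsilon/4}$ and $N$ is large, then Theorem 11 applies. In both families, the number of partitions of $N$ is $\exp(\gamma\sqrt N+O(\log N))$ for a constant $\gamma>0$. Deleting the first row and column shows that the remaining partitions form a proportion $O(\exp(-cN^{\varepsilon/4}))$. $\square$

*Remark.* Theorem 11 applies equally to the area polynomials of Fuss–Catalan paths and of rational Dyck paths, once they are sufficiently long, for slopes in any fixed compact subinterval of $(0,\infty)$. Since the $a_m$ are the even Betti numbers of the Schubert variety of $\lambda$, Corollary 13 says that these are unimodal for almost all Grassmannian Schubert varieties of dimension $N$.

## Appendix. Auxiliary results

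**Theorem A1** (Björner and Ekedahl [2, Theorem A], for Grassmannians). *For every $\lambda$, we have $a_i\le a_j$ whenever $0\le i<j\le|\lambda|-i$.*

The next statement combines two known results.

**Theorem A2.** *Under $\mathbb P$, the number $N$ of ones, or of zeros, in a fixed set of positions satisfies*
$$\mathbb P(|N-\mathbb EN|\ge a)\le2\exp\Big(-\frac{a^2}{2(a+\mathbb EN)}\Big),\qquad a>0.$$

*Proof.* The sets $\{i:x_i=1\}$, $x\in\Omega$, are the bases of a lattice path matroid [3], and $\mathbb P$ is proportional to the product of the weights $e^{-ti}$ over the basis. Brändén and Huh [4] proved that the basis generating polynomial of a matroid is Lorentzian, and that nonnegative linear substitutions preserve this property. A bivariate Lorentzian polynomial has ultra log-concave coefficients without internal zeros. Hence $j!\,\mathbb P(N=j)$ is log-concave without internal zeros. For the number of zeros, use the dual matroid. For all distributions of this kind, the stated bound is due to Aravinda, Marsiglietti and Melbourne [1]. $\square$

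**Fact A3** (Gibbs' variational principle). *For a real function $f$ on a finite set and a random element $x$ of that set, $H(x)+\mathbb Ef(x)\le\log\sum e^f$. Equality holds when the distribution of $x$ is proportional to $e^f$.*

**Fact A4** (Fortuin, Kasteleyn and Ginibre [6]). *Let $\nu$ be a probability measure on a finite distributive lattice with $\nu(a)\nu(b)\le\nu(a\vee b)\nu(a\wedge b)$. Then conditioning on a decreasing event does not increase the probability of an increasing event.*

The last fact is a form of the Edgeworth expansion.

**Fact A5.** *Let $L\ge1$ and $0<\theta_0\le1$, and let finitely many numbers $b_i\in[0,1/\theta_0]$ be given. Put $\tau^2=L^2+\sum b_i^2$, and suppose that $\tau\theta_0\ge\Lambda$. Then there is an even function $\psi$ with $-2\tau^{-2}\le\psi''\le-\frac12\tau^{-2}$ such that, uniformly in $y$,*
$$\frac1{2\pi}\int_{-\theta_0}^{\theta_0}e^{-L^2\theta^2/2-\mathrm iy\theta}\prod_i\cos(b_i\theta)\,d\theta=e^{\psi(y)}+O(n^{-20}).$$

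*Proof.* The integrand has modulus at most $e^{-\tau^2\theta^2/2}$, so the range $|\tau\theta|>\log n$ is negligible. We have $\sum_i(b_i/\tau)^{2j}\le\Lambda^{2-2j}$ for $j\ge2$. Expand $\log\cos$, and then the exponential, to a sufficiently high fixed order. For $|\tau\theta|\le\log n$ this gives
$$e^{-L^2\theta^2/2}\prod_i\cos(b_i\theta)=e^{-\tau^2\theta^2/2}(1+P_1(\tau\theta))+O(n^{-20}),$$
where $P_1$ is an even polynomial of bounded degree with coefficients $O(\Lambda^{-2})$. The integral therefore equals
$$\frac{e^{-y^2/(2\tau^2)}}{\tau\sqrt{2\pi}}\big(1+P_2(y/\tau)\big)+O(n^{-20}),$$
where $P_2$ is a polynomial of the same kind. Let $\chi$ be a fixed smooth even function with values in $[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Then
$$\psi(y)=-\log(\tau\sqrt{2\pi})-\frac{y^2}{2\tau^2}+\chi\Big(\frac y{\tau\log n}\Big)\log\big(1+P_2(y/\tau)\big)$$
has the required properties. $\square$
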